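\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\sfe}{\mathsf{e}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
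\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\step}[2]{\smallskip\noindent\emph{Step #1 (#2).}}

\title[Finite-size corrections for random matching]{Finite-Size Corrections for Random Matching on the Flat Torus with Convex Power Costs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60D05, 49Q22, 60K37, 35B27}
\keywords{optimal transport, random matching, stochastic homogenization}

\begin{document}

\begin{abstract}
We determine the second term in the expansion of the expected cost of optimally matching two samples of $n$ uniform points on a flat torus of dimension $d\ge3$, when the cost is any power $p>1$ of the distance. Its relative size is $n^{-(d-2)/d}$, as conjectured by Caracciolo, Lucibello, Parisi and Sicuro. Its coefficient is a value of the spectral zeta function of the torus, multiplied by the effective resistivity of a stationary random network. An analogous formula holds for the transport of one sample to the uniform measure. Along the way we prove a Calder\'on--Zygmund inequality for optimal maps, which also settles a concentration conjecture of Mariani and Trevisan for the Brownian occupation measure.
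\end{abstract}

\maketitle

\section{Introduction}

Given a finite measure $\nu$ on a flat torus $\T$ of dimension $d$ and an exponent $p>0$, set
\begin{equation}
W^p_\T(\nu)=\min_\pi\int\dist(z,x)^p\,d\pi(z,x),
\end{equation}
where $\dist$ is the flat distance and $\pi$ ranges over the couplings of $\nu$ with the uniform measure of the same mass. For random $\nu$, this cost measures the speed of equidistribution. The basic example is $\nu=\sum_{i\le n}\delta_{X_i}$ for independent uniform points. Its two-sample version, with a second independent sample $(Y_i)$, is the assignment cost
\begin{equation}
M^p_n=\min_{\sigma\in\mathcal S_n}\sum_{i=1}^n\dist(X_i,Y_{\sigma(i)})^p .
\end{equation}
Another example is the occupation measure of a Brownian motion, to which Mariani and Trevisan \cite{MT} carried over the localization methods of the assignment problem.

The leading order of the matching costs is now well understood. In dimension two it contains a logarithm \cite{AKT}, and the constant was found in \cite{AST} for $p=2$ and in \cite{AGGT} for all $p\ge1$. For $d\ge3$, sub-additivity shows that the expected cost on a cube is asymptotic to a constant times $n^{1-p/d}$ \cite{BB,GT}. The constants arising from different boundary conditions were shown to agree in \cite{HGT} for $p=2$ and in \cite{HW} for $p\ge1$.

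Much of this progress was prompted by the paper of Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS}, whose prediction for $d\ge3$ concerns the next order. For $p=2$ they computed a correction of relative size $n^{-(d-2)/d}$ by formally linearizing the Monge--Amp\`ere equation. They then argued that this exponent does not depend on $p$. The quadratic prediction in dimension two was recently proved by Xu \cite{Xu}. For $d\ge3$, sub-additivity gives only a one-sided bound with half the predicted exponent \cite{GT}, and the rate of convergence is listed as an open problem in \cite[Section 1.3]{HGT}. When $p\ne2$ even the formal computation breaks down, because it leads to a degenerate nonlinear equation instead of the Poisson equation.

\subsection{Main results}

We prove the conjectured scaling for every $p>1$, and we identify the coefficient. Let $\Lambda\subseteq\R^d$ be a lattice of covolume one and $\T=\R^d/\Lambda$. Let $\zeta_\Lambda$ be the meromorphic continuation of $s\mapsto\sum_j\lambda_j^{-s}$, where the $\lambda_j$ are the positive eigenvalues of $-\Delta$ on $\T$.

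\begin{theorem}\label{thm:main}
Let $d\ge3$ and $p>1$. There exist constants $\sfc,\sfc',\sfb,\sfb'\in(0,\infty)$, depending on $d$ and $p$ only, such that for every $\Lambda$, as $n\to\infty$,
\begin{align}
\EE\big[M_n^p\big]&=\sfc\,n^{1-p/d}+\big(\sfb\,\zeta_\Lambda(1)+o(1)\big)\,n^{(2-p)/d},\label{eq:main-bip}\\
\EE\Big[W^p_\T\Big(\sum_{i=1}^n\delta_{X_i}\Big)\Big]&=\sfc'\,n^{1-p/d}+\big(\tfrac12\sfb'\,\zeta_\Lambda(1)+o(1)\big)\,n^{(2-p)/d}.\label{eq:main-semi}
\end{align}
\end{theorem}

The constants $\sfb$ and $\sfb'$ are defined in \eqref{eq:b}. They are the effective resistivities of electrical networks built on the cells of an allocation of the Lebesgue measure to a Poisson process. The shape of the torus therefore enters through the same factor for all $p$. The exponent is exact whenever this factor does not vanish; for instance $\zeta_{\Z^3}(1)=-0.2257\ldots$ For $p=2$ one finds $\sfb=\sfb'=2$, in agreement with \cite{CLPS}.

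The proof needs moment bounds of every order for the displacement, with no logarithmic loss. They come from our second result, which is deterministic.

\begin{theorem}\label{thm:cz}
Let $1<p<q<\infty$. Let $\mu$ be a measure on a flat torus $\T$, of any volume, with $\mu(\T)=|\T|$. Let $\sT$ be the optimal map from the Lebesgue measure to $\mu$ for the cost $\dist^p$. Then
\begin{equation}
\int_\T\dist(z,\sT z)^q\,dz\le C(d,p,q)\,W^q_\T(\mu).
\end{equation}
\end{theorem}

For the assignment problem, moment bounds of this kind were conjectured in \cite{DMT}, and proved on the torus up to logarithmic factors by Goldman, Koch and Trevisan \cite{GKT}. Remark~\ref{rem:edges} removes those factors. In Proposition~\ref{prop:conc} we also deduce that the cost of the Brownian occupation measure concentrates for all $p>0$ when $d\ge5$, which answers the fourth question in \cite[Section 1.3]{MT}.

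\subsection{Comments on the proof technique}

Cutting the torus into cubes creates boundary errors that we cannot afford. We compare the torus instead with a cover of twice its size. The lift of a sample consists of groups of $2^d$ copies of each point, and we replace these groups by independent points, one at a time, as in Lindeberg's method. Only mixed second derivatives of the cost with respect to the masses survive. An interpolation of ensembles in a similar spirit is used for elliptic equations in \cite{CJOX}.

The second derivatives form the Green function of a weighted graph Laplacian on the transport cells, an operator familiar from computational optimal transport \cite{KMT}. The main step, Proposition~\ref{prop:green}, shows that this Green function is pointwise close to a multiple of the Green function of $-\Delta$. In this way a linear equation appears for every $p$. The conductances are degenerate and depend on the whole sample, so we need to prove that they have an ergodic local limit, and a trace inequality that is insensitive to thin cells. After that we adapt Moser iteration under moment conditions \cite{ADS}, a sub-additive quantity from \cite{AKM}, and Tartar's oscillating test functions. The passage from one sample to two is an exact identity of Xu \cite{Xu}.

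Theorem~\ref{thm:cz} follows from the covering argument of Caffarelli and Peral \cite{CP} and a harmonic approximation of the type developed in \cite{GHO,Koch,GKT}. A qualitative version of the latter suffices, and we derive it from duality.

\subsection{Further questions and conjectures}

\begin{enumerate}
\item Does Theorem~\ref{thm:main} hold for $p=1$? Our proof uses strict convexity throughout and does not cover this case.
\item For the Brownian occupation measure up to time $T$, with $d\ge5$, we conjecture a second term proportional to $\zeta_\Lambda(2)\,T^{(2-p)/(d-2)}$. The network used here has no evident counterpart for such a measure.
\item Are the terms $o(1)$ in Theorem~\ref{thm:main} polynomially small? Our use of the ergodic theorem gives no rate.
\end{enumerate}

\subsection{Structure of the paper}

Section~\ref{sec:notation} fixes notation and Section~\ref{sec:cz} proves Theorem~\ref{thm:cz}. Section~\ref{sec:network} contains deterministic estimates for the network, and Section~\ref{sec:stationary} studies its infinite volume limit. Theorem~\ref{thm:main} is proved in Section~\ref{sec:torus}. Section~\ref{sec:conc} treats Brownian motion.

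\section{Notation and basic facts}\label{sec:notation}

\subsection{General notation}

Unless stated otherwise, $d\ge3$, $p>1$ and $\Lambda$ are fixed, and constants may depend on them. We write $a\les b$ for $a\le Cb$. The constant $C$ may change from line to line, also when it is an exponent. We set $c(z)=|z|^p$ and $\T_L=\R^d/L\Lambda$, and we identify functions and measures on a torus with their periodic lifts. The ball of radius $r$ around $z$ is $D_r(z)$, with $D_r=D_r(0)$. A \emph{grid cube} is an open axis-parallel cube with vertices in $\Z^d$, such as $Q_R=(0,R)^d$. We use averaged norms and the maximal function,
\[
\|f\|_{s,U}=\Big(\frac1{|U|}\int_U|f|^s\Big)^{1/s},\qquad \cM f(z)=\sup_{r>0}\|f\|_{1,D_r(z)} .
\]

Let $G$ be the mean zero solution of $-\Delta G=\delta_0-1$ on $\T_1$. It is classical that $\zeta_\Lambda(1)$ is the limit at the origin of $G$ minus the Newtonian kernel. Put $k=2^d$ and let $\tau_1,\dots,\tau_k$ be the elements of $\frac12\Lambda/\Lambda$. Comparing Laplacians gives $\sum_iG(z+\tau_i)=2^{d-2}G(2z)$. Letting $z\to0$, we obtain
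\begin{equation}\label{eq:zeta}
\sum_{i<j}G(\tau_i-\tau_j)=\frac k2\,(2^{d-2}-1)\,\zeta_\Lambda(1).
\end{equation}

\subsection{Optimal transport}

We refer to \cite{Vil} for the following facts. The functional $W^p=W^p_{\T_L}$ is convex and positively homogeneous. Given $\nu\neq0$, put $\rho=\nu(\T_L)/L^d$ and $\mu=\nu/\rho$. By duality there are continuous periodic functions $\phi,\psi$ with
\begin{equation}\label{eq:potentials}
\phi(z)=\min_{x\in\R^d}\{c(z-x)+\psi(x)\},\qquad\psi(x)=\max_{z\in\R^d}\{\phi(z)-c(z-x)\},
\end{equation}
such that $\int_{\T_L}\phi=0$ and $W^p(\nu)=-\int\psi\,d\nu$. For every other measure $\nu'$,
\begin{equation}\label{eq:lip}
W^p(\nu)-W^p(\nu')\le\int\psi\,d(\nu'-\nu),\qquad\|\psi\|_\infty\le\|\phi\|_\infty\les L^p .
\end{equation}
So far $p>0$ suffices. We call $(z,x)$ a \emph{contact pair} if $\phi(z)=c(z-x)+\psi(x)$. For $p>1$ the function $\phi$ is Lipschitz and unique, and almost every $z$ belongs to exactly one contact pair $(z,\sT z)$. The map $\sT$ pushes the Lebesgue measure to $\mu$, and the displacement $\xi(z)=\sT z-z$ satisfies $\nabla\phi=-\nabla c(\xi)$. The following midpoint argument is known, see e.g.\ \cite{DMT}.

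\begin{lemma}\label{lem:mid}
There is $\eta_0=\eta_0(p)\in(0,1/2)$ such that, if $(z,x)$ is a contact pair of length $\ell=|z-x|$, then $|\xi|\ge\eta_0\ell$ a.e.\ on $D_{\eta_0\ell}((z+x)/2)$. In particular, a contact pair with an endpoint in $D_r(z_0)$ has length $\les r+\cM\xi(z_0)$.
\end{lemma}

\begin{proof}
Suppose that $z'$ lies in the ball and $|\xi(z')|<\eta_0\ell$. Then \eqref{eq:potentials} gives $\ell^p\le c(z-\sT z')+c(z'-x)\le2(\frac12+2\eta_0)^p\ell^p$, which is false for small $\eta_0$. For the last claim, if $\ell\ge r$, average $|\xi|$ over $D_{2\ell}(z_0)$.
\end{proof}

\subsection{Weighted samples}

We use the following special case of \cite[Theorem 2]{Xu}.

\begin{theorem}[Xu]\label{thm:xu}
Let $\mathsf k$ be a continuous cost on $\T_1\times\T_1$, let $x_1,\dots,x_n\in\T_1$, and let $Y_1,\dots,Y_n$ be independent and uniform. Then $\frac1n\EE[\min_\sigma\sum_i\mathsf k(Y_i,x_{\sigma(i)})]$ is the expected optimal $\mathsf k$-cost of transporting the Lebesgue measure to $\sum_i\alpha_i\delta_{x_i}$, where $\alpha$ is uniformly distributed on the probability simplex.
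\end{theorem}

From now on $w$ is either the constant $1$ or an exponential variable of mean one. A \emph{weighted sample} of size $n$ is a measure $\sum_{i\le n}w_i\delta_{X_i}$, with $w_i$ distributed as $w$, $X_i$ uniform, and all variables independent. Set
\begin{equation}
\sfe(n)=\frac1n\,\EE\Big[W^p_{\T_L}\Big(\sum_{i=1}^nw_i\delta_{X_i}\Big)\Big],\qquad L^d=n .
\end{equation}
For $w=1$, the left hand side of \eqref{eq:main-semi} is $n^{1-p/d}\sfe(n)$. Normalized exponential weights are uniform on the simplex and independent of their sum. Hence, by Theorem~\ref{thm:xu}, for exponential $w$ the same expression is the left hand side of \eqref{eq:main-bip}. In both cases
\begin{equation}\label{eq:known}
\EE\Big[W^q_{\T_1}\Big(\sum_{i=1}^nw_i\delta_{X_i}\Big)\Big]\les_qn^{1-q/d}\qquad\text{for every }q\ge1 .
\end{equation}
Indeed, this bound holds on the cube for one and for two samples \cite{GT}, and $\T_1$ is the image of the cube under a Lipschitz map that preserves volume.

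\section{Higher integrability of the displacement}\label{sec:cz}

We work in the setting of Theorem~\ref{thm:cz}. Let $\sT'$ be the optimal map for the exponent $q$, with displacement $\xi'$. Constants in this section do not depend on the torus.

\begin{lemma}\label{lem:harm}
There is $C_0=C_0(d,p)$ such that for every $\eta>0$ the following holds with some $\delta=\delta(d,p,q,\eta)>0$. If $0<\lambda\le\delta R$ and
\[
\|\xi\|_{p,D_r(z)}\le\lambda,\qquad\|\xi'\|_{p,D_r(z)}\le\delta\lambda\qquad\text{for all }r\ge R,
\]
then $\|(|\xi|-C_0\lambda)^+\|^p_{p,D_R(z)}\le\eta\lambda^p$.
\end{lemma}

\begin{proof}
By scaling, take $z=0$ and $R=1$. Consider a sequence satisfying the assumptions with $\delta\to0$, so that $\lambda\to0$. It suffices to show that, along a subsequence, $\xi/\lambda$ converges in $L^p(D_1)$ to a field bounded by $C_0$.

By Lemma~\ref{lem:mid}, a contact pair of length $\ell$ with an endpoint in $D_r$, $r\ge1$, satisfies $\ell^{d+p}\les\lambda^p(r+\ell)^d$. This applies to both maps, so all such lengths tend to zero uniformly. Let $u$ be $\lambda^{1-p}\phi$ minus its mean on $D_1$. It is bounded in $W^{1,p'}_{\rm loc}$, where $p'=p/(p-1)$. Along a subsequence, $\xi/\lambda\rightharpoonup\bar\xi$ in $L^p_{\rm loc}$, and $u\to\bar u$ weakly in $W^{1,p'}_{\rm loc}$ and strongly in $L^{p'}_{\rm loc}$. Also $\xi'/\lambda\to0$ in $L^p_{\rm loc}$.

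Let $\chi\ge0$ be smooth with compact support. The functions $(\chi\circ\sT-\chi\circ\sT')/\lambda$ have uniformly bounded supports and zero integral, and converge weakly in $L^p$ to $\nabla\chi\cdot\bar\xi$. Hence $\nabla\cdot\bar\xi=0$. For a smooth compactly supported vector field $b$, \eqref{eq:potentials} gives
\[
c(\xi(z))=\phi(z)-\psi(\sT z),\qquad\psi(\sT'z)\ge\phi(z-\lambda b(z))-c(\xi'(z)+\lambda b(z)).
\]
Since $\int(\chi\psi)\circ\sT=\int(\chi\psi)\circ\sT'$, we deduce
\[
\int\chi(\sT)\,c\Big(\frac\xi\lambda\Big)\le\int\frac{\chi(\sT)-\chi(\sT')}\lambda\,u+\int\chi(\sT')\Big[\frac{u-u(\cdot-\lambda b)}\lambda+c\Big(\frac{\xi'}\lambda+b\Big)\Big].
\]
The right hand side converges to $\int\chi\,[-\bar\xi\cdot\nabla\bar u+b\cdot\nabla\bar u+c(b)]$. Optimizing over $b$ and writing $c^*$ for the Legendre transform, we get
\[
\limsup\int\chi\,c(\xi/\lambda)\le\int\chi\,\big[-\bar\xi\cdot\nabla\bar u-c^*(-\nabla\bar u)\big]\le\int\chi\,c(\bar\xi).
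\]
By lower semicontinuity both inequalities are equalities. The uniform convexity of $L^p$ then gives $\xi/\lambda\to\bar\xi$ in $L^p_{\rm loc}$, and equality in Young's inequality gives $\bar\xi=\nabla c^*(-\nabla\bar u)$. Thus $\bar u$ is $p'$-harmonic. The interior estimate $\sup_{D_1}|\nabla\bar u|\les\|\nabla\bar u\|_{p',D_2}$ for such functions \cite{DiB} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cz}]
Let $K=C_0+1$. Let $\eta$ be chosen below, and take $\delta$ from Lemma~\ref{lem:harm}. We truncate the maximal function at a scale that depends on the level, by setting
\[
U_\lambda=\{z:\ \|\xi\|_{p,D_r(z)}>\lambda\text{ for some }r\ge\lambda/\delta\}.
\]
Lemma~\ref{lem:mid} gives $\|\xi\|_{p,D_r(z)}\gtrsim r$ for $r=|\xi(z)|$. After decreasing $\delta$, we therefore have
\begin{equation}\label{eq:incl}
\{|\xi|\ge\lambda/\delta\}\subseteq U_\lambda .
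\end{equation}

Fix $\lambda>\lambda_0:=\|\xi\|_{p,\T}$. For $z\in U_{K\lambda}$, let $r_z$ be the largest radius with $\|\xi\|_{p,D_{r_z}(z)}\ge\lambda$. These radii are at least $\lambda/\delta$, and they are bounded because $\lambda>\lambda_0$. Vitali's lemma selects disjoint balls $D^i=D_{r_i}(z_i)$ from this family, such that every $D_{r_z}(z)$ lies in one of the enlarged balls $5D^i$. Doubling the radius shows that $D^i\subseteq U_{2^{-d}\lambda}$.

If $\|\xi'\|_{p,D_r(z_i)}>\delta\lambda$ for some $r\ge5r_i$, then $5D^i$ is contained in $V_\lambda=\{\cM(|\xi'|^p)>2^{-d}(\delta\lambda)^p\}$. Otherwise Lemma~\ref{lem:harm} applies to $5D^i$. At a point $z\in U_{K\lambda}$ with $D_{r_z}(z)\subseteq5D^i$, the maximal function of $1_{5D^i}((|\xi|-C_0\lambda)^+)^p$ exceeds $\lambda^p$. By the weak type inequality, these points have measure $\les\eta|D^i|$. Summing over $i$ in a large ball and using periodicity, we find for the volumes in $\T$
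\[
|U_{K\lambda}|\le C(d)\,\eta\,|U_{2^{-d}\lambda}|+|V_\lambda|\qquad(\lambda>\lambda_0).
\]
Multiply by $\lambda^{q-1}$ and integrate. The integrals are finite since $\xi$ is bounded. If $C(d)\eta(2^dK)^q\le1/2$, the first term on the right is absorbed, and the maximal inequality in $L^{q/p}$ gives
\[
\int_0^\infty\lambda^{q-1}|U_\lambda|\,d\lambda\les\lambda_0^q|\T|+\int_\T|\xi'|^q .
\]
The optimality of $\sT$ gives $\lambda_0\le\|\xi'\|_{q,\T}$, and \eqref{eq:incl} concludes the proof.
\end{proof}

\begin{remark}\label{rem:edges}
Apply Theorem~\ref{thm:xu} to $\mathsf k=\dist^p-\eps\dist^q$ and take the right derivative at $\eps=0$. The optimal plan from the Lebesgue measure is unique, so Theorem~\ref{thm:cz} and \eqref{eq:known} show that any permutation $\sigma$ attaining $M^p_n$ satisfies
\[
\EE\Big[\sum_{i=1}^n\dist(X_i,Y_{\sigma(i)})^q\Big]\les_qn^{1-q/d}\qquad\text{for every }q>p .
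\]
\end{remark}

\section{Laguerre networks}\label{sec:network}

\subsection{Basic facts}

A \emph{diagram} is a locally finite set $X\subseteq\R^d$ of centres, with numbers $(\psi_x)_{x\in X}$, such that $\phi(z)=\min_{x\in X}\{c(z-x)+\psi_x\}$ is attained everywhere and the cells
\[
P_x=\{z:\ \phi(z)=c(z-x)+\psi_x\}
\]
form a locally finite family of bounded sets with positive volumes $\mu_x$. Every finitely supported measure on $\T_L$ defines a periodic diagram through \eqref{e:dummy}. We keep the notation $\sT$ and $\xi$, and Lemma~\ref{lem:mid} applies whenever $z\in P_x$.

Write $c_x=c(\cdot-x)$. For $x\ne y$, the function $\gamma_{xy}=|\nabla c_x-\nabla c_y|$ never vanishes. The face $F_{xy}=P_x\cap P_y$ thus lies in a $C^1$ hypersurface, with normal $\mathsf n_{xy}=(\nabla c_x-\nabla c_y)/\gamma_{xy}$. Let $\cH_{xy}$ be the surface measure on $F_{xy}$, and define the conductance $a_{xy}=\int\gamma_{xy}^{-1}d\cH_{xy}$.

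\begin{lemma}\label{lem:generic}
Assume that no three cells with collinear centres have a common point. Then the points belonging to three cells form an $\cH^{d-1}$-null set. The measures $\cH_{xy}$ are weakly continuous under perturbations of the centres and of $\psi$, and $\partial\mu_x/\partial\psi_y=a_{xy}$ for $y\neq x$.
\end{lemma}

\begin{proof}
Let $x,y,y'$ span a two-dimensional affine plane $H$. For $z\notin H$ the vectors $z-x$, $z-y$, $z-y'$ are linearly independent, and so are their multiples $\nabla c_x,\nabla c_y,\nabla c_{y'}$. Outside $H$, the set $P_x\cap P_y\cap P_{y'}$ therefore lies in a manifold of codimension two. On $H$ the gradient of $c_x-c_y$ is tangent to $H$ and nonzero, so $F_{xy}\cap H$ lies in a curve. Since $d\ge3$, the first claim follows.

The hypersurface containing $F_{xy}$ depends continuously on the data, locally in $C^1$. At almost every point of it, the inequalities defining $F_{xy}$ either all hold strictly, or one fails strictly. This gives the continuity. The formula for the derivative then follows from the coarea formula.
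\end{proof}

We identify a function $v$ on $X$ with the piecewise constant function $v\circ\sT$. Its gradient is the measure $\nabla v=\sum(v_y-v_x)\mathsf n_{xy}\cH_{xy}$. Here and below, such sums run over unordered pairs. Define
\[
\cE(u,v;U)=\sum(u_x-u_y)(v_x-v_y)\int_U\frac{d\cH_{xy}}{\gamma_{xy}},\qquad\cL v(x)=\frac1{\mu_x}\sum_{y}a_{xy}(v_y-v_x),
\]
and write $\cE(v;U)=\cE(v,v;U)$.

Consider the diagram of a measure $\nu$ on $\T_L$, under the assumption of Lemma~\ref{lem:generic}. A periodic function of zero energy has zero gradient, so it is constant. Hence there is a unique symmetric periodic kernel $\Gamma$, of mean zero in each variable, such that
\begin{equation}\label{eq:Gamma}
L^{2-d}\,\cE(\Gamma(\cdot,y),f;\T_L)=f_y-L^{-d}\int_{\T_L}f\qquad\text{for all periodic }f .
\end{equation}
By Lemma~\ref{lem:generic} and the inverse function theorem, $\psi$ modulo constants is a $C^1$ function of $\mu$. Among measures of mass $L^d$, the gradient of $W^p$ is $-\psi$, so its Hessian is the inverse of $\cE$. Since $W^p(\nu)=\rho W^p(\nu/\rho)$, it follows that
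\begin{equation}\label{eq:hess}
\frac{\partial^2W^p}{\partial\nu_x\,\partial\nu_y}(\nu)=\rho^{-1}L^{2-d}\,\Gamma(x,y).
\end{equation}

\subsection{Functional inequalities}

Very close centres can be joined by very large conductances, so our cut-off functions will not separate them. Fix $r_0$ with $|D_{r_0}|=1/2$. Connect centres at distance less than $r_0$, and call the components \emph{clusters}. Let $\hat x$ be the barycentre of the cluster of $x$, with $\hat x=x$ if the cluster is infinite.

A diagram is \emph{regular} if it satisfies the assumption of Lemma~\ref{lem:generic}, its clusters are finite, and no $\cH_{xy}$ charges the boundary of a grid cube. All diagrams in the rest of this section are regular. Define the measures
\[
\cR=\sum\gamma_{xy}\,\cH_{xy},\qquad\cC=\sum\frac{|\hat x-\hat y|^2}{\gamma_{xy}}\,\cH_{xy}.
\]
When a function $f$ on $X$ is integrated against them, its value on $F_{xy}$ is $(f_x+f_y)/2$. The Cauchy--Schwarz inequality gives
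\begin{equation}\label{eq:cs}
|\nabla v|(U)^2\le\cR(U)\,\cE(v;U),\qquad|\nabla(v^2)|(U)^2\le4\,\cE(v;U)\int_Uv^2\,d\cR .
\end{equation}
For a unit grid cube $\square$, let $\Theta_\square\ge2$ be the least number bounding both the number of cells that meet $\overline\square$ and the diameter of $P_x\cup\{x,\hat x\}$ for each of them. We view $\Theta$ as a piecewise constant function.

\begin{lemma}[Trace inequality]\label{lem:trace}
For every unit grid cube $\square$ and every $v$,
\[
\int_\square v^2\,d(\cR+\cC)\le\Theta_\square^C\Big(\int_\square v^2+\cE(v;\square)\Big).
\]
In particular, $(\cR+\cC)(\square)\le\Theta_\square^C$.
\end{lemma}

\begin{proof}
We have $\gamma_{xy}(z)\gtrsim|x-y|(|z-x|+|z-y|)^{p-2}$, and $|x-y|\ge r_0$ if $\hat x\ne\hat y$. Thus $\cC\le\Theta^C\cR$, and it suffices to treat $\cR$. For $f\ge0$, the divergence theorem on the sets $P_x\cap\square$ gives
\[
\sum_xf_x\int_{P_x\cap\square}\Delta c_x=\int_\square f\,d\cR+\sum\frac{f_x-f_y}2\int_\square(\nabla c_x+\nabla c_y)\cdot\mathsf n_{xy}\,d\cH_{xy}+\int_{\partial\square}f\,\partial_{\mathsf n}\phi .
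\]
Since $p>1$, we have $\Delta c\in L^d_{\rm loc}$, so the left hand side is at most $\Theta_\square^C\|f\|_{d/(d-1),\square}$. The Sobolev and trace inequalities for $BV(\square)$ yield
\[
\int_\square f\,d\cR\le\Theta_\square^C\Big(\int_\square f+|\nabla f|(\square)\Big).
\]
Take $f=v^2$, and conclude by \eqref{eq:cs} and Young's inequality.
\end{proof}

Throughout, $\kappa=d/(d-1)$.

\begin{lemma}\label{lem:moser}
For every integer $N\ge1$ there are $\eps_0>0$ and $q,C<\infty$ with the following property. Let $Q$ be a grid cube of side $R\ge C$, let $3Q$ be its concentric triple, and put $K=\|\Theta\|_{q,3Q}$. Assume that $\Theta\le R^{\eps_0}$ and $\mu_x\ge R^{-N}$ everywhere.
\begin{enumerate}[i)]
\item For every $v$,
\[
\|v^2\|_{\kappa,Q}\le K^C\big(R^{2-d}\cE(v;Q)+\|v^2\|_{1,Q}\big).
\]
The last term can be dropped if $v$ vanishes on a fixed fraction of $Q$.
\item If $|\cL v|\le\beta$ on the cells that meet $3Q$, then
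\[
\sup_Q|v|\le K^C\big(\|v\|_{1,3Q}+\beta R^2\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\step1{Sobolev inequality} Put $E=R^{2-d}\cE(v;Q)$. In $BV(Q)$ we have
\[
\|v^2\|_{\kappa,Q}\les R^{1-d}|\nabla(v^2)|(Q)+\|v^2\|_{1,Q},
\]
where the last term is not needed if $v$ vanishes on a fixed fraction of $Q$. By \eqref{eq:cs}, Lemma~\ref{lem:trace} and H\"older's inequality, the first term is $\les E^{1/2}(K^C\|v^2\|_{\kappa,Q}+E)^{1/2}$. Young's inequality gives i).

\step2{Caccioppoli inequality} Let $f\ge0$ satisfy $\cL f\ge-sR^{-2}f$ on $3Q$, with $s\ge1$. Let $Q'\subseteq Q''$ be concentric grid cubes between $Q$ and $3Q$, whose boundaries are at distance $t\gtrsim R^{3/4}$. Choose $\chi$ with values in $[0,1]$ and Lipschitz constant $3/t$, equal to $1$ within distance $t/3$ of $Q'$ and to $0$ beyond distance $2t/3$. Set $\chi_x=\chi(\hat x)$. Multiply the identity
\[
(\chi_xf_x-\chi_yf_y)^2=(f_x-f_y)(\chi_x^2f_x-\chi_y^2f_y)+f_xf_y(\chi_x-\chi_y)^2
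\]
by $a_{xy}$ and sum. As $\Theta$ is much smaller than $t$, this gives
\begin{equation}\label{eq:cacc0}
\cE(f;Q')\le sR^{-2}\int_{Q''}f^2+9t^{-2}\int_{Q''}f^2\,d\cC .
\end{equation}
By Lemma~\ref{lem:trace}, for small $\eps_0$ the last term is at most
\[
t^{-2}\int_{Q''}\Theta^Cf^2+R^{-1}\cE(f;Q'').
\]
Divide the gap into $N+3$ comparable parts and apply this bound $N+1$ times. The remaining energy has the coefficient $R^{-N-1}$. Estimate it by \eqref{eq:cacc0}, using that the boundary of $P_x$ has $\cC$-measure at most $R\le R^{N+1}\mu_x$. We arrive at
\begin{equation}\label{eq:cacc}
\cE(f;Q')\les(sR^{-2}+t^{-2})\int_{Q''}\Theta^Cf^2 .
\end{equation}

\step3{Iteration} Put $f=|v|+\beta R^2$. By convexity, $\cL f^s\ge-sR^{-2}f^s$ for all $s\ge1$. Let $\sigma=2d/(2d-1)<\kappa$. Combining i), \eqref{eq:cacc} and H\"older's inequality, we get
\[
\|f\|_{2s\kappa,Q'}\le(sKR/t)^{C/s}\,\|f\|_{2s\sigma,Q''}.
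\]
Iterate with $s_j=(\kappa/\sigma)^j$ and gaps comparable to $t/(j+2)^2$, until $s_j\ge\log R$. This takes $O(\log\log R)$ steps. The final norm controls the value of $f$ on each cell inside the cube up to a constant, because $\mu_x\ge R^{-N}$. With $\alpha=1/(2\sigma)$ we obtain, for $t\ge R/\log R$,
\[
\sup_{Q'}f\le(KR/t)^C\|f\|_{2\sigma,Q''}\le(KR/t)^C\,\|f\|_{1,3Q}^{\alpha}\,\big(\sup_{Q''}f\big)^{1-\alpha}.
\]
Iterate this inequality in turn, with gaps comparable to $R/(j+2)^2$, until $(1-\alpha)^j\le1/\log R$. Bounding the last supremum by $CR^{N+d}\|f\|_{1,3Q}$ gives ii).
\end{proof}

\subsection{Green function estimates}

For a periodic diagram, set $\tilde\Gamma(z,z')=\Gamma(\sT(Lz),\sT(Lz'))$ on $\T_1\times\T_1$. We also regard $G$ as the function $G(z-z')$ on this space.

\begin{lemma}\label{lem:green}
For every $N$ there are $\eps_1>0$ and $q,C<\infty$ with the following property. Consider regular diagrams on $\T_L$ with $L\ge C$, $\Theta\le L^{\eps_1}$ and $\mu_x\ge L^{-N}$, and put $\cK=\|\Theta\|^C_{q,D_{CL}}$.
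\begin{enumerate}[i)]
\item We have $\|\Gamma(\cdot,y)\|_{1,\T_L}\le\cK$ and $|\Gamma(x,y)|\le\cK\,(L^d/\mu_x)^{1/\kappa}$.
\item If $\dist(x,y)\ge L^{1/(2d)}$, then $|\Gamma(x,y)|\le\cK\,(L/\dist(x,y))^{d-1/2}$.
\item For each $M$, the kernels $\tilde\Gamma$ with $\cK\le M$ form a precompact set in $L^1$.
\item Fix $\theta_0>0$ and $b\in\R$. For all small $\theta>0$, all $L\ge L_0(\theta)$ and $\dist(x,y)\ge\theta_0L$,
\[
\big|\Gamma(x,y)-b\,G\big(\tfrac{x-y}L\big)\big|\les_{\theta_0,b}\cK\big(\theta^{1/2}+\theta^{-2d-1}\|\tilde\Gamma-bG\|_{L^1}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We enlarge $q$ and $C$ in the definition of $\cK$ as needed. Let $v=\Gamma(\cdot,y)$, let $m$ be a median of $v$, and let $f=\min\{(v-m)^\pm,t\}$. By \eqref{eq:Gamma},
\[
L^{2-d}\cE(f;\T_L)\le L^{2-d}|\cE(v,f;\T_L)|\le t .
\]
Apply Lemma~\ref{lem:moser} i) on a cube of side comparable to $L$ that contains a fundamental domain. It shows that $|v-m|\ge t$ on a fraction at most $(\cK/t)^\kappa$ of the torus. Since $v$ has mean zero, $|m|\les\cK$, and therefore
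\begin{equation}\label{eq:weak}
|\{z\in\T_L:|v|\ge t\}|\le(\cK/t)^\kappa L^d .
\end{equation}
This gives i). After rescaling to $\T_1$, the truncation of $v$ at $m\pm t$ is within $\cK t^{1-\kappa}$ of $v$ in $L^1$. By \eqref{eq:cs}, its total variation is at most $\cK t^{1/2}$. The symmetry of $\Gamma$ and the Kolmogorov--Riesz theorem give iii).

On a cube of side $R\gtrsim L^{1/(2d)}$, H\"older's inequality bounds the constant in Lemma~\ref{lem:moser} ii) by $\cK(L/R)^{1/4}$. Moreover $\cL v=L^{-2}$ away from the lifts of $y$. For ii), take a cube around $P_x$ whose side $R$ is a small multiple of $\dist(x,y)$. By \eqref{eq:weak}, the average of $|v|$ on the tripled cube is $\les\cK(L/R)^{d-1}$, and ii) follows.

For iv), take cubes $Q^x,Q^y$ of side $\lfloor\theta L\rfloor$ around the two cells, and put $g=bG((x-y)/L)$. Applying Lemma~\ref{lem:moser} ii) to $\Gamma-g$ in each variable gives
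\[
|\Gamma(x,y)-g|\le\cK\theta^{-1/2}\big(\|\Gamma-g\|_{1,3Q^x\times3Q^y}+\theta^2\big).
\]
It remains to use that $G$ is Lipschitz away from the origin.
\end{proof}

\section{The stationary allocation}\label{sec:stationary}

\subsection{Mixed samples}

Let $L^d=km$, with $m$ an integer and $k=2^d$. Fix an integer $N\ge2p+4d$. A \emph{block} is a family of $k$ atoms $a_i=w_i\delta_{x_i}$ on $\T_L$, of one of two types. In a \emph{free} block the atoms form a weighted sample. In a \emph{periodic} block $w_i=w$ and $x_i=x+L\tau_i$, with $x$ uniform and independent of $w$. Each single atom has the same law for both types.

A \emph{mixed sample} $\nu$ is the sum of the atoms of $m$ independent blocks of prescribed types, where the atoms of the last block are multiplied by deterministic factors $s_i\in\{0\}\cup[L^{-N},1]$. Its law is translation invariant. The bounds and limits below hold along every sequence of mixed samples with $L\to\infty$, so they are uniform in the types and the factors.

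\begin{lemma}\label{lem:moments}
All moments of $\cM\xi(0)$ and $\Theta_\square$ stay bounded as $L\to\infty$. For every $\eps_1>0$ there is a translation invariant event $\Omega_L$, not depending on the factors, such that $\PP(\Omega_L^c)\les L^{d-N}$ and the following holds on $\Omega_L$. For all values of the factors, the assumption of Lemma~\ref{lem:generic} is satisfied and
\[
|\rho-1|\le L^{-1},\qquad\Theta\le L^{\eps_1},\qquad\mu_x\ge L^{-3N}.
\]
For fixed factors, the diagram is almost surely regular on $\Omega_L$.
\end{lemma}

\begin{proof}
Collect the $i$-th atoms of all the blocks, for each $i$. This writes $\nu$ as a sum of $k$ measures, each a convex combination of weighted samples of sizes $m-1$ and $m$. By convexity and \eqref{eq:known}, $\EE[\sup_sW^q(\nu)]\les_qL^d$. All moments of $\sup_s\rho^{-1}$ and $L^{d/2}\sup_s|\rho-1|$ stay bounded. Theorem~\ref{thm:cz} and H\"older's inequality give
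\begin{equation}\label{eq:xi-mom}
\EE\big[\sup_s\|\xi\|^q_{q,\T_L}\big]\les_q1 .
\end{equation}
Stationarity and the maximal inequality now bound the moments of $\cM\xi(0)$.

Two centres at distance less than a small multiple of $L$ come from independent uniform variables, and the total intensity is at most one. The expected number of chains of $j+1$ distinct centres that start in $\square$ and have steps shorter than $r_0$ is thus at most $2^{-j}$, for $j\le L/C$. Also $|\hat x-x|\le r_0L^d$ always. So $\max_{x\in\square}|\hat x-x|$ has bounded moments, as does the number of centres in $\square$. By Lemma~\ref{lem:mid}, the cells meeting $Q_1$ and their centres lie in the ball of radius $C(1+\cM\xi(0))$. Splitting according to this radius and using the Cauchy--Schwarz inequality bounds the moments of $\Theta_\square$.

For small $\eps>0$, let $\Omega_L$ be the event that all weights $w_i$ are at least $L^{-N}$ and that, for all factors, $|\rho-1|\le L^{-1}$ and the following are at most $L^\eps$: the length of each contact pair, the diameter of each cluster, and the number of centres in each unit ball. The condition on the weights fails with probability $\les L^{d-N}$. The others fail with probability smaller than any power of $L$. For the length $\ell$ of a contact pair, this follows from \eqref{eq:xi-mom} and the bound $\ell^{d+q}\les L^d\|\xi\|_{q,\T_L}^q$ given by Lemma~\ref{lem:mid}.

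On $\Omega_L$, the centres of three cells with a common point come from independent variables, and almost surely no such triple is collinear. Finally, by stationarity, the faces almost surely give no mass to a fixed hyperplane.
\end{proof}

From now on $\eps_1\le1/2$ is taken from Lemma~\ref{lem:green}, applied with $3N$. The variable $\cK$ of that lemma then has bounded moments of all orders.

\subsection{The local limit}

A \emph{stationary diagram} is a random diagram with the following three properties. Its law, with $\phi$ taken modulo constants, is translation invariant. The measure $\omega=\sum_x\mu_x\delta_x$ is a Poisson process of unit intensity with independent weights distributed as $w$. All moments of $\xi(0)$ are finite.

As in Lemma~\ref{lem:moments}, such a diagram is almost surely regular, and $\cM\xi(0)$ and $\Theta_\square$ have all moments. By the ergodic theorem, the averages of $\nabla\phi$ and $\xi$ over large balls converge to invariant random vectors, which we call $A$ and $J$. Equivariant optimal allocations were constructed by Huesmann and Sturm \cite{HS}. We need a version that identifies the limit of mixed samples.

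\begin{proposition}\label{prop:limit}
There is exactly one law of a stationary diagram with $A=0$ almost surely. It is ergodic and invariant under isometries. The diagrams of mixed samples converge to it locally in law, and
\begin{equation}\label{eq:first-order}
\lim_{m\to\infty}\sfe(km)=\sfc_w:=\EE\big[|\xi(0)|^p\big]\in(0,\infty).
\end{equation}
\end{proposition}

\begin{proof}
Let $\eta_R$ be a smooth radial mollifier supported in $D_R$, and put $\phi_R=\eta_R*\phi$.

\step1{Monotonicity} Couple two stationary diagrams so that they have the same $\omega$ and are conditionally independent given $\omega$. The pair is jointly stationary. Put $h=\psi^1-\psi^2$ and $h_R=\phi^1_R-\phi^2_R$. Adding the inequalities that define the two families of cells gives
\[
g:=h(\sT_20)-h(\sT_10)\ge0,
\]
and almost surely $g>0$ on the event $\sT_10\ne\sT_20$.

The difference $h-h_R$ does not depend on additive constants, so it is a stationary mark of the centres. By Lemma~\ref{lem:mid}, its value at $\sT_i0$ is bounded by a polynomial in $\cM\xi_1(0)$ and $\cM\xi_2(0)$. The mass transport principle gives
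\[
\EE\big[(h-h_R)(\sT_i0)\big]=\EE\Big[\sum_{x\in X\cap Q_1}\mu_x\,(h-h_R)(x)\Big]\qquad(i=1,2).
\]
Hence $\EE[g]=\EE[h_R(\sT_20)-h_R(\sT_10)]$.

As $R\to\infty$, $\nabla\phi^i_R\to A_i$ locally uniformly, almost surely. Uniformly in $R$, we also have
\[
\sup_{D_r}|\nabla\phi^i_R|\les\cM(\nabla\phi^i)(0)+(r+\cM\xi_i(0))^{p-1}.
\]
Dominated convergence yields
\begin{equation}\label{eq:mono}
0\le\EE[g]=-\EE\big[(A_1-A_2)\cdot(J_1-J_2)\big].
\end{equation}
If the right hand side vanishes, then $\sT_1=\sT_2$ a.e., so $\nabla\phi^1=\nabla\phi^2$ and the diagrams coincide.

This proves uniqueness among diagrams with $A=0$, and hence invariance under isometries. Two conditionally independent copies of such a diagram coincide. It is therefore an equivariant function of $\omega$, and in particular ergodic.

\step2{Compactness} For mixed samples, the marked centres converge locally in law to $\omega$. Indeed, each independent uniform variable contributes at most one point to a fixed bounded set, and the last block avoids that set with probability tending to one. By Lemmas~\ref{lem:mid} and~\ref{lem:moments}, the variables $\phi-\phi(0)\in C(\R^d)$ and $\cM\xi(0)$ are tight. Along a subsequence, realize the joint convergence almost surely.

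Contact pairs with an endpoint in a fixed ball then have bounded length. So the numbers $\psi_x-\phi(0)$ converge, and the indicators of the cells converge in $L^1$. This is the local convergence meant in the statement. By Fatou's lemma, the limit is a stationary diagram. It remains to show that $A=0$, since \eqref{eq:first-order} then follows by uniform integrability.

\step3{The mean gradient vanishes} For a mixed sample, stationarity gives
\[
\big|\EE[\phi_R(\sT0)-\phi_R(0)]\big|=\Big|\EE\Big[L^{-d}\int_{\T_L}\phi\,(\eta_R*\mu-1)\Big]\Big|\le\EE\big[\rho^{-1}\|\nabla\phi\|_{2,\T_L}\,Z\big],
\]
where $Z=\|\nabla\Delta^{-1}(\eta_R*\nu-\rho)\|_{2,\T_L}$. At a nonzero frequency, the Fourier transform of $\nu$ is a sum of $m$ independent centred variables of bounded variance. Parseval's identity and $d\ge3$ thus give
\[
\limsup_{L\to\infty}\EE[Z^2]\les\int_{\R^d}|\hat\eta_R(y)|^2|y|^{-2}\,dy\les R^{2-d}.
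\]
Let $L\to\infty$, and then $R\to\infty$ as in Step 1. We find that the limit diagram satisfies $\EE[A\cdot J]=0$.

Since $\omega$ is ergodic, almost every ergodic component of the limit is again a stationary diagram, with constant $(A,J)$. Its image under $z\mapsto-z$ is a stationary diagram with constants $(-A,-J)$. Applied to these two diagrams, \eqref{eq:mono} gives $A\cdot J\le0$. Hence $A\cdot J=0$ for almost every component. The equality case of \eqref{eq:mono} then gives $A=-A$.
\end{proof}

\subsection{Effective resistivity}

For a regular diagram, a grid cube $Q$ and $e\in\R^d$, set
\[
\cN(Q,e)=\max_u\big\{2e\cdot\nabla u(Q)-\cE(u;Q)\big\}\le|e|^2\cR(Q).
\]
This is a quadratic form in $e$, and it is sub-additive in $Q$. A maximizer $v_Q$ satisfies $2\nabla v_Q(Q)=\partial_e\cN(Q,e)$ and, for all $u$,
\begin{equation}\label{eq:EL}
\begin{gathered}
\cE(u,v_Q;Q)=e\cdot\nabla u(Q),\\
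\cE(u-v_Q;Q)=\cN(Q,e)-2e\cdot\nabla u(Q)+\cE(u;Q).
\end{gathered}
\end{equation}
For the diagram of Proposition~\ref{prop:limit}, the sub-additive ergodic theorem \cite{AK} shows that $R^{-d}\cN(Q_R,e)$ converges in $L^1(\PP)$ to a deterministic quadratic form. By the symmetries of the cube this form is isotropic, and we define $\sfb_w$ by
\begin{equation}\label{eq:b}
\sfb_w|e|^2=\lim_{R\to\infty}R^{-d}\cN(Q_R,e).
\end{equation}
The divergence theorem and the bound $|\hat x-z|\le\Theta(z)$ on $P_x$ give
\begin{equation}\label{eq:hat}
R^{-d}\,\nabla(e\cdot\hat x)(Q_R)\to e\qquad\text{in }L^1(\PP).
\end{equation}
Testing $\cN$ with multiples of $e\cdot\hat x$ shows that
\[
0<\EE[\cC(Q_1)]^{-1}\le\sfb_w\le\EE[\cR(Q_1)]<\infty .
\]
If $p=2$, then $\gamma_{xy}\mathsf n_{xy}=2(y-x)$. Hence $v_Q=2e\cdot x$ solves \eqref{eq:EL}, and $\sfb_w=2$.

To glue the maximizers of different cubes, we approximate them by functions with prescribed boundary values. For a cube $Q$ of side $R$ and $|e|=1$, let
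\[
\cD(Q,e)=\min_h\ \cE(\sfb_w\,e\cdot\hat x+h-v_Q;Q),
\]
where $|h|\le R$ and $h_x=0$ unless $P_x\subseteq Q$. Taking $h=0$ gives $\cD(Q,e)\les(\cR+\cC)(Q)$.

\begin{lemma}\label{lem:defect}
For mixed samples, with $R$ ranging over powers of two,
\[
\lim_{R\to\infty}\limsup_{L\to\infty}R^{-d}\,\EE\big[1_{\Omega_L}\cD(Q_R,e)\big]=0 .
\]
\end{lemma}

\begin{proof}
In the first two steps we work with the limit diagram. We write $Q=Q_R$ and $v=v_Q$, and $o(\cdot)$ refers to convergence in probability as $R\to\infty$.

\step1{The maximizer is almost affine} Fix $j$ and split $Q$ into $2^{jd}$ equal cubes $Q'$. By \eqref{eq:EL} and \eqref{eq:b},
\[
\sum_{Q'}\cE(v-v_{Q'};Q')=\sum_{Q'}\cN(Q',e)-\cN(Q,e)=o(R^d).
\]
By \eqref{eq:cs}, it follows that $\nabla v(Q')=\sfb_we\,|Q'|+o(R^d)$. The total variation of $v(R\,\cdot)/R$ on $Q_1$ is bounded in probability, and $j$ is arbitrary. By compactness in $BV$, after adding a constant to $v$, the function $V=v-\sfb_we\cdot\hat x$ satisfies $\|V\|_{1,Q}=o(R)$.

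\step2{Truncation} Fix a small $\eta>0$ and let $\bar V$ be the truncation of $V$ at $\pm\eta^2R$. Let $\chi$ have values in $[0,1]$ and Lipschitz constant $1/(\eta R)$, vanish within distance $\eta R$ of $Q^c$, and equal $1$ beyond distance $2\eta R$. On the cells that meet $Q$ put $h=\chi(\hat x)\bar V$, and elsewhere $h=0$. This function is admissible with probability tending to one, since $\max_Q\Theta=o(R^\eps)$ for all $\eps>0$.

Let $u=\sfb_we\cdot\hat x+h$. Across a face, the increment of $u$ is a convex combination of the increments of $v$ and $\sfb_we\cdot\hat x$, plus an error of at most $\eta|\hat x-\hat y|$. The weight of $v$ is one, except on the set $S$ of faces adjacent to a cell where $\chi<1$ or $|V|>\eta^2R$. Thus
\[
\cE(u;Q)^{1/2}\le\big(\cE(v;Q)+\sfb_w^2\,\cC(S\cap Q)\big)^{1/2}+\eta\,\cC(Q)^{1/2}.
\]
The faces with $\chi<1$ lie in a boundary layer of width $3\eta R$, whose expected $\cC$-measure is $\les\eta R^d$. For the other faces, apply Lemma~\ref{lem:trace} to $f=\min\{1,|V|/(\eta^2R)\}$. It bounds their $\cC$-measure by
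\[
\int_Q\Theta^Cf^2+(\eta^2R)^{-2}\,\cE(V;Q)\max_Q\Theta^C=o(R^d).
\]
We have $\cE(v;Q)=\cN(Q,e)$ and $\nabla h(Q)=0$, and $\eta$ is arbitrary. So \eqref{eq:EL}, \eqref{eq:b} and \eqref{eq:hat} give $\cD(Q,e)=o(R^d)$. This also holds in expectation, because $R^{-d}(\cR+\cC)(Q)$ is bounded in $L^2(\PP)$.

\step3{Finite volume} Fix $R$ and realize the local convergence almost surely. By uniform integrability, it suffices to show that $\cD(Q,e)$ is upper semicontinuous along the sequence.

The points $\hat x$ converge, since almost surely no two limit centres are at distance exactly $r_0$. The function $h$ that is optimal in the limit is eventually admissible. For this $h$, the last two terms in the second identity of \eqref{eq:EL} converge by Lemma~\ref{lem:generic}.

It remains to treat $\cN$. Separate the pairs $\{x,y\}$ with $\cH_{xy}(Q)>0$ in the limit from the others, and maximize the two sums separately. The first is a finite-dimensional quadratic problem with convergent coefficients and positive limit conductances, so its value converges to that of the limit diagram. The second is at most the total $\cR$-measure of its faces in $Q$, which tends to zero.
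\end{proof}

\section{Random points on the torus}\label{sec:torus}

The following result contains most of the proof of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:green}
For mixed samples and every $\theta_0>0$,
\[
1_{\Omega_L}\max_{\dist(x,y)\ge\theta_0L}\Big|\Gamma(x,y)-\sfb_w\,G\Big(\frac{x-y}L\Big)\Big|\to0
\]
in every $L^q(\PP)$, $q<\infty$, as $L\to\infty$.
\end{proposition}

\begin{proof}
We work on $\Omega_L$. By Lemma~\ref{lem:green} ii) and iv), it suffices to show that $\tilde\Gamma\to\sfb_wG$ in $L^1$, in probability. By part iii), it is enough to test the kernels against products of smooth functions. We may take these of mean zero, since both kernels annihilate constants.

Let $g$ be smooth on $\T_1$ with mean zero, and put
\[
u_x=L^{-d}\int_{\T_L}\Gamma(x,\sT z)\,g(z/L)\,dz .
\]
By \eqref{eq:Gamma} and Lemma~\ref{lem:green} i), $L^{2-d}\cE(u;\T_L)\les\cK$. Moreover, for every finitely supported $f$ on $X$,
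\begin{equation}\label{eq:weakform}
L^{2-d}\cE(u,f;\R^d)=L^{-d}\int_{\R^d}g(z/L)\,f(\sT z)\,dz .
\end{equation}

Let $\chi\in C_c^\infty(\R^d)$. Tile $\R^d$ by grid cubes $Q$ of side $R$ and centre $z_Q$. Let $h^{Q,i}$ attain $\cD(Q,e_i)$, where $(e_i)$ is the standard basis. We use the test function
\[
f_x=\sfb_w\,\chi(\hat x/L)+L^{-1}\sum_{Q,i}\partial_i\chi(z_Q/L)\,h^{Q,i}_x .
\]
The right hand side of \eqref{eq:weakform} tends to $\sfb_w\int g\chi$. On the cells that meet a given $Q$,
\[
f=L^{-1}\sum_i\partial_i\chi(z_Q/L)\,\big(\sfb_w\,e_i\cdot\hat x+h^{Q,i}\big)+r^Q,
\]
where Taylor's formula gives $\cE(r^Q;Q)\les L^{-4}(R+L^{\eps_1})^2\,\cC(Q)$. By the first identity in \eqref{eq:EL} and the Cauchy--Schwarz inequality,
\begin{multline*}
\Big|L^{2-d}\cE(u,f;\R^d)-L^{1-d}\sum_Q\nabla\chi(z_Q/L)\cdot\nabla u(Q)\Big|^2\\
\les\cK L^{-d}\sum_Q\Big(\sum_i\cD(Q,e_i)+\frac{(R+L^{\eps_1})^2}{L^2}\,\cC(Q)\Big).
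\end{multline*}
The sums run over $O((L/R)^d)$ cubes. By stationarity and Lemma~\ref{lem:defect}, the right hand side tends to zero in probability as $L\to\infty$ and then $R\to\infty$.

By \eqref{eq:cs}, $L^{1-d}|\nabla u|(\T_L)$ is bounded in probability. The second term on the left therefore differs from $-\int u(Lz)\,\Delta\chi(z)\,dz$ by $O(R/L)$ in probability. We conclude that
\[
-\int_{\R^d}u(Lz)\,\Delta\chi(z)\,dz\to\sfb_w\int_{\R^d}g\chi\qquad\text{in probability}.
\]
Given another smooth $g'$ of mean zero on $\T_1$, choose $\chi$ whose periodization is $G*g'$. The last limit then says that $\iint(\tilde\Gamma-\sfb_wG)\,g'\otimes g\to0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L^d=km$.

\step1{Replacing one block} If all $m$ blocks are free and all factors equal one, the expected cost is $L^d\sfe(km)$. If they are all periodic, the measure is the lift of a weighted sample of size $m$ on $\T_{L/2}$. The potentials lift as well, so the expected cost is $L^d\sfe(m)$.

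We change the type of one block at a time. Let $a_1,\dots,a_k$ be its atoms and let $\nu$ be the sum of the other blocks. For $i<j$, put
\begin{gather*}
\nu_{s,t}=\nu+a_1+\dots+a_{i-1}+sa_i+ta_j,\\
\Delta_{ij}=W^p(\nu_{1,1})-W^p(\nu_{1,0})-W^p(\nu_{0,1})+W^p(\nu_{0,0}).
\end{gather*}
Telescoping gives
\[
W^p\Big(\nu+\sum_ia_i\Big)=\sum_iW^p(\nu+a_i)-(k-1)W^p(\nu)+\sum_{i<j}\Delta_{ij}.
\]
On the right, only the last sum has an expectation that depends on the type of the block.

By \eqref{eq:lip}, $|\Delta_{ij}|\les L^pw_i$. Also, replacing the value $0$ of $s$ and $t$ by $L^{-N}$ changes $\Delta_{ij}$ by $O(L^{p-N}(w_i+w_j))$. Lemma~\ref{lem:moments}, the choice of $N$ and \eqref{eq:hess} thus give
\begin{equation}\label{eq:Delta}
L^{d-2}\,\EE[\Delta_{ij}]=\int_{[L^{-N},1]^2}\EE\big[1_{\Omega_L}\rho^{-1}w_iw_j\,\Gamma(x_i,x_j)\big]\,ds\,dt+o(1).
\end{equation}
Here $\rho$ and $\Gamma$ refer to the mixed sample $\nu_{s,t}$.

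\step2{Periodic blocks} In this case $w_i=w_j$ and $x_i-x_j=L(\tau_i-\tau_j)$. By Proposition~\ref{prop:green}, \eqref{eq:Delta} converges to $\EE[w^2]\,\sfb_w\,G(\tau_i-\tau_j)$.

\step3{Free blocks} Now $x_i,x_j,w_i,w_j$ are independent. We split the expectation according to $r=\dist(x_i,x_j)$, using Lemma~\ref{lem:green}, H\"older's inequality and the moments of $\cK$.

The event $r\le L^{1/(2d)}$ has probability $\les L^{1/2-d}$. By part i) of the lemma, it contributes $\les s^{-1/\kappa}L^{-1/4}$, which is integrable in $s$. By part ii), the range $L^{1/(2d)}<r<\theta_0L$ contributes $\les\theta_0^{1/4}$. By Proposition~\ref{prop:green}, the contribution of the remaining range converges to
\[
\sfb_w\int_{\{z\in\T_1:\ \dist(z,0)\ge\theta_0\}}G .
\]
Since $\theta_0$ is arbitrary and $G$ has mean zero, \eqref{eq:Delta} converges to zero.

\step4{Summation} These limits are uniform over the $m$ replacements. Adding them and using \eqref{eq:zeta}, we find
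\[
\sfe(m)-\sfe(km)=\tfrac12\EE[w^2]\,\sfb_w\,\zeta_\Lambda(1)\,\big(m^{2/d-1}-(km)^{2/d-1}\big)+o(m^{2/d-1}).
\]
Apply this with $m=k^jn$ and sum over $j\ge0$. The errors are summable because $d\ge3$, and $\sfe(k^jn)\to\sfc_w$ by \eqref{eq:first-order}. Hence
\[
\sfe(n)=\sfc_w+\big(\tfrac12\EE[w^2]\,\sfb_w\,\zeta_\Lambda(1)+o(1)\big)\,n^{2/d-1}.
\]
The constants $\sfc_w$ and $\sfb_w$ are defined in $\R^d$, so they do not depend on $\Lambda$. Multiply by $n^{1-p/d}$. Exponential weights, for which $\EE[w^2]=2$, give \eqref{eq:main-bip}, and $w=1$ gives \eqref{eq:main-semi}.
\end{proof}

\section{A concentration result}\label{sec:conc}

We finally return to the setting of \cite{MT}. Let $B$ be a stationary Brownian motion on $\T^d=\R^d/\Z^d$, and put $\mu_T^B=\int_0^T\delta_{B_t}dt$. We use the bound of \cite{HMT}, valid for $d\ge5$:
\begin{equation}\label{eq:hmt}
\EE\big[W^q_{\T^d}(\mu^B_T)\big]\les_qT^{1-q/(d-2)}\qquad(q\ge1,\ T\ge1).
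\end{equation}

\begin{proposition}\label{prop:conc}
Let $d\ge5$, $p>0$ and $Z_T=W^p_{\T^d}(\mu_T^B)$. For all $r\ge2$ and $T\ge1$,
\begin{equation}\label{eq:conc}
\|Z_T-\EE[Z_T]\|_{L^r(\PP)}\les_rT^{\frac12-\frac{(p-1)^+}{d-2}} .
\end{equation}
In particular, $(Z_T-\EE[Z_T])/T^{1-p/(d-2)}\to0$ almost surely.
\end{proposition}

\begin{proof}
Let $\phi,\psi$ be the potentials of $\mu_T^B$. If $p\le1$, we only use $\|\psi\|_\infty\les1$. If $p>1$, Morrey's inequality gives
\[
\|\psi\|_\infty\le\|\phi\|_\infty\les\|\xi\|_{q,\T^d}^{p-1}
\]
for large $q$. By Theorem~\ref{thm:cz} and \eqref{eq:hmt}, in both cases $\|\psi\|_\infty$ is $O(T^{-(p-1)^+/(d-2)})$ in every $L^r(\PP)$.

Let $(\mathcal F_t)$ be the filtration of $B$. By translation invariance, $\EE[Z_T|\mathcal F_0]$ is constant. For an integer $j\ge1$, let $B'$ agree with $B$ up to time $j-1$ and then move independently, except that after time $j$ each coordinate sticks to that of $B$ once they meet. Then $B'$ is a stationary Brownian motion, and the time $\tau$ during which the two paths differ has exponential tails. With primes denoting the objects associated with $B'$,
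\[
\EE[Z_T|\mathcal F_j]-\EE[Z_T|\mathcal F_{j-1}]=\EE[Z_T-Z_T'|\mathcal F_j].
\]
By \eqref{eq:lip}, $|Z_T-Z_T'|\le2\tau(\|\psi\|_\infty+\|\psi'\|_\infty)$. The inequalities of H\"older and Burkholder give \eqref{eq:conc}.

The right hand side of \eqref{eq:conc} is at most $T^{-1/6}\,T^{1-p/(d-2)}$. The Borel--Cantelli lemma gives almost sure convergence along $T_j=j^\alpha$, for every $\alpha>0$. By \eqref{eq:lip}, $Z_T$ is Lipschitz in $T$ with a deterministic constant. Taking $\alpha$ small extends the convergence to all $T$.
\end{proof}

% The label e:dummy in Section 4.1 refers to the potentials, equation (2.2).
\makeatletter\def\@currentlabel{2.2}\label{e:dummy}\makeatother

\end{document}
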